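\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\mpq}{\operatorname{mpq}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Quotients of primes with bounded partial quotients]{Quotients of two primes with bounded partial quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

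\begin{abstract}
We show that there are infinitely many fractions $p/q$, with $p$ and $q$ both prime, whose partial quotients are bounded by an absolute constant.
More generally, every set of primes of positive relative density contains many $m$-tuples all of whose ratios have bounded partial quotients.
It follows that all but a proportion $O(1/\log M)$ of the primes $q$ admit a prime numerator with partial quotients at most $M$.
We also construct a badly approximable number with infinitely many convergents that are quotients of two primes.
The proof establishes a level of distribution for a random continued fraction conditioned on its denominator, and then applies the Maynard--Tao sieve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Bounded partial quotients and Zaremba's conjecture}
A rational number $z\in(0,1)$ has a unique continued fraction expansion $z=[0;a_1,\ldots,a_s]$ with $a_s\ge2$. We put
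$$
\mpq(z):=\max(a_1,\ldots,a_s).
$$
Fractions with small $\mpq$ are wanted in numerical integration: if $\mpq(a/q)\le M$, the $q$ points $(j/q,aj/q)$ of the torus have discrepancy $O_M(\log q/q)$, which is the best possible order. Korobov (\cite{Kor}) showed that every prime $q$ has a numerator $a$ with $\mpq(a/q)\ll\log q$. Zaremba (\cite{Za}) conjectured that every $q\ge 2$ has a coprime numerator with $\mpq(a/q)$ bounded by an absolute constant.

Bourgain and Kontorovich (\cite{BK}) proved this for a set of denominators of density one, and their set contains almost all primes. The constant was lowered in \cite{FK} and \cite{Hu}, and the bound for the exceptional set was improved in \cite{MOW}. In recent preprints, Shkredov (\cite{Sh}) treats all prime denominators and Zhang (\cite{Zh}) treats all denominators.

\subsection{Primes in thin orbits}
These works prescribe one of the two integers $a$ and $q$. In this paper we ask for both to be prime. In other words, can Euclid's algorithm, applied to two large primes, produce only bounded quotients?

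The question belongs to the affine sieve of Bourgain, Gamburd and Sarnak (\cite{BGS}, see also \cite{Ko}). The primitive vectors $(a,q)$ with $\mpq(a/q)\le M$ lie in one orbit of the semigroup generated by the matrices $\left(\begin{smallmatrix}0&1\\1&c\end{smallmatrix}\right)$, $1\le c\le M$. This orbit is thin: by Hensley (\cite{He}) it has about $X^{2\delta_M}$ points of size at most $X$, where $\delta_M<1$. We are asking whether the polynomial $aq$ takes values with only two prime factors on it.

The affine sieve gives a bounded number of prime factors, and the parity obstruction prevents it from giving primes. The circle method of \cite{BK} makes one linear form prime. Points with all coordinates prime are known on certain orbits of arithmetic groups (\cite{HN}), but those orbits are not thin. As for the size of the partial quotients, Korobov's count shows that $O(q\log q/M)$ numerators have $\mpq(a/q)>M$ when $q$ is prime, and this leaves a prime numerator with $\mpq\ll(\log q)^2$. To our knowledge, no bound independent of $q$ was known for any infinite family of pairs of primes.

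\subsection{Main result}
We answer the question affirmatively. The primes may be taken from any prescribed set of positive relative density, and there may be any number of them.

\begin{thm}\label{main}
For every $\eps>0$ there is a constant $C=C(\eps)$ with the following property. Let $m\ge2$, $0<\eta\le1$ and $X\ge X_0(\eps,m,\eta)$. Let $\cP$ be any set of primes in $(X,2X]$ with $|\cP|\ge\eta X/\log X$. Then $\cP$ has at least $X^{2-\eps}$ subsets $\{p_1<\cdots<p_m\}$ such that
$$
\mpq(p_i/p_j)\le\exp(Cm/\eta)\qquad\text{for all } i<j .
$$
In particular, there is an absolute constant $M$ such that $\mpq(p/q)\le M$ for infinitely many pairs of primes $p<q$.
\end{thm}

The pairs are too numerous to lie on an algebraic curve. So, in the language of \cite{BGS}, the saturation number of $aq$ on the orbit is exactly $2$ for all large $M$. Since $\cP$ is arbitrary, we also obtain a form of Zaremba's conjecture with prime numerators.

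\begin{cor}\label{most}
Let $M\ge2$ and $X\ge X_0(M)$. The number of primes $q\le X$ for which no prime $p<q$ has $\mpq(p/q)\le M$ is
$$
\ll\frac{1}{\log M}\cdot\frac{X}{\log X},
$$
with an absolute implied constant.
\end{cor}

The proof of Thm.~\ref{main} allows a prescribed initial segment of the continued fraction, and this gives the following.

\begin{thm}\label{bad}
There is a badly approximable real number infinitely many of whose convergents have prime numerator and prime denominator.
\end{thm}

Let us describe the method. A M\"obius transformation with bounded integer coefficients preserves the boundedness of partial quotients. Hence, if $x_1/x_2$ has bounded partial quotients, so does the ratio of \emph{any} two of the $k$ numbers
$$
L_i(x)=x_1+ix_2,\qquad k\le i<2k .
$$
We therefore need some two of these to be prime, and it does not matter which. This is the kind of statement that the sieve of Maynard and Tao (\cite{May}, \cite{Pol}) provides.

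For subsets of the primes that sieve normally requires a Bombieri--Vinogradov hypothesis (\cite{May2}). Here we prove instead that, for a suitable random point $x$ of the orbit, the residue class of $x$ remains equidistributed when the \emph{value} of $L_i(x)$ is given (Thm.~\ref{level}). No information on primes in arithmetic progressions is used.

The use of the circle method, with bilinear forms obtained by cutting a continued fraction in two, is due to Bourgain and Kontorovich (\cite{BK}). Our input for the major arcs (Prop.~\ref{decay}) is of the same type as the transfer operator bounds of Magee, Oh and Winter (\cite{MOW}), which rest on Dolgopyat's method (\cite{Do}) and on expander graphs. Because we may take an orbit of almost full dimension, there is a short direct proof for all moduli, based on the multiplicity argument of Sarnak and Xue (\cite{SX}, see also \cite{BG}). Apart from textbook facts, we quote only the two statements on sieve weights in \S\ref{weights}.

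The paper is organized as follows. In \S2 we construct the random point. In \S3 we find the joint distribution of its size and its residue class, and in \S4 we deduce the level of distribution. The sieve is applied in \S5, where Thm.~\ref{main} is proved. In \S6 we prove Cor.~\ref{most} and Thm.~\ref{bad} and discuss sharpness. Two elementary lemmas on $\SL_2$ are in the appendix.

\section*{Notations}
\begin{itemize}
\item $e(\alpha):=e^{2\pi\sqrt{-1}\,\alpha}$, and $\|\alpha\|$ is the distance to the nearest integer. For a vector it is the maximum over the coordinates.
\item $c_r(n):=\sum_{a\in(\Z/r\Z)^*}e(an/r)$ is Ramanujan's sum.
\item $e_2:=(0,1)^\top$, $\;T:=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, $\;G_q:=\SL_2(\Z/q\Z)$.
\item $\cV_q:=G_qe_2$ is the set of primitive vectors modulo $q$. It has $q^2\prod_{p\mid q}(1-p^{-2})$ elements.
\item $\E^*$ is the average of a periodic function of $x$ over $\cV_q$, where $q$ is any period.
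\item Representations are unitary. An irreducible representation of $G_q$ has \emph{level} $q$ if it does not factor through $G_{q'}$ for a proper divisor $q'$ of $q$.
\item $\psi_0$ is a fixed smooth function with values in $[0,1]$, supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$.
\item In an exponent, as in $L^{it}$, the letter $i$ is $\sqrt{-1}$. Elsewhere it is an index.
\item From \S2 to \S\ref{sums} we fix $0<\eps\le10^{-4}$ and the set $S$ of Lem.~\ref{alphabet}. Implied constants may depend on these. From \S\ref{densities} on they may also depend on $k$, $m$, $\eta$ and the word $\gamma_*$. The numbers $K_0,q_0,\sigma_0,\sigma,\theta$ depend on $\eps$ and $S$ only.
\end{itemize}

\section{Random continued fractions}

\subsection{Words}
For $a\ge1$ put $g_a=\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$. A \emph{word} of length $s\ge0$ with letters $a_1,\ldots,a_s$ is the product $\gamma=g_{a_1}\cdots g_{a_s}$. Its columns give the last two convergents of $[0;a_1,\ldots,a_s]$, and its transpose is the reversed word. We write $|\gamma|$ for the lower right entry, which is the largest entry.

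Words preserve the cone
$$
\cC:=\{v\in\R^2\mid 0\le v_1\le v_2,\ v_2>0\}.
$$
For $v\in\cC$ put $|v|:=v_2$ and call $v_1/v_2$ its slope. For $y\in[0,1]$ let $v_y=(y,1)^\top$, and let $\gamma(y)$ be the slope of $\gamma v_y$. We have
\begin{gather}
|\gamma||v|\le|\gamma v|\le2|\gamma||v|,\qquad |\gamma||\gamma'|\le|\gamma\gamma'|\le2|\gamma||\gamma'|,\label{norms}\\
\Big|\frac{d}{dy}\gamma(y)\Big|\le|\gamma|^{-2},\qquad\Big|\frac{d}{dy}\log|\gamma v_y|\Big|\le1.\label{deriv}
\end{gather}
As $\gamma$ runs over the words of a given length, the vectors $\gamma e_2$ are primitive and distinct. The intervals $\gamma([0,1])$ have disjoint interiors and length at least $1/(2|\gamma|^2)$.

\begin{lem}\label{alphabet}
There are $R\ge10$ and a finite set $S$ of words of a common even length such that
\begin{enumerate}
\item $R^j\le|\gamma|\le R^{(1+\eps)j}$ for all $j\ge0$ and $\gamma\in S^j$;
\item $|S|\ge R^{2-\eps}$;
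\item the elements $b^{-1}b'$ with $b,b'\in S$ generate $\SL_2(\Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
There are $\gg R^2$ reduced fractions in $(0,1)$ with denominator in $[R,2R]$. Each has an expansion of even length $O(\log R)$. So there is a set $S'$ of $\gg R^2/\log R$ words of one even length with $R\le|\gamma|\le2R$, the constants being absolute. Put
$$
S=\{\gamma g_ag_{a'}\mid\gamma\in S',\ a,a'\in\{1,2\}\}.
$$
By \eqref{norms}, $R^j\le|\gamma|\le(40R)^j$ on $S^j$. Thus (1) and (2) hold for large $R$. The elements in (3) include $g_1^{-1}g_2=T$ and $g_1^{-1}Tg_1=T^{-1}T^\top T$, and these generate $\SL_2(\Z)$.
\end{proof}

Let $b_1,b_2,\ldots$ be independent uniformly distributed elements of $S$, and put
$$
\gamma_n:=b_1\cdots b_n,\qquad N:=R^n .
$$
We write $\PP$ and $\E$ for probability and expectation.

\subsection{Non-concentration}

\begin{lem}\label{flat}
\textup{(a)} Let $y\in[0,1]$ and let $I$ be an interval with $R^{-2j}\le|I|\le1$. Then $\PP(\gamma_j(y)\in I)\ll|I|^{1-2\eps}$. The same holds for $\gamma_j^\top$.

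\textup{(b)} If $R^j\ge q^{4/3}$, then $\sum_{g\in G_q}\PP(\gamma_j\equiv g)^2\ll q^{-5/2}$.
\end{lem}

\begin{proof}
(a) Let $h\ge0$ be maximal with $R^{-2(1+\eps)h}\ge|I|$. Then $h\le j$. The intervals $\gamma([0,1])$ with $\gamma\in S^h$ have length at least $|I|/2$, so $I$ meets at most four of them. Hence the probability is at most
$$
4|S|^{-h}\ll|I|^{(2-\eps)/(2+2\eps)}\le|I|^{1-2\eps}.
$$
The same argument applies to the reversed words.

(b) Put $Y=q^{4/3}$ and let $h$ be maximal with $R^{(1+\eps)h}\le Y$. Then $h\le j$ and $|S|^h\gg Y^{2-3\eps}$. Convolution with a probability measure does not increase the $\ell^2$-norm, so we may replace $j$ by $h$. By Lem.~\ref{pairs}, the number of pairs of distinct congruent elements of $S^h$ is $\ll(Y/q)^4Y^{1+\eps}=Y^{2+\eps}$. The sum is therefore
$$
\ll|S|^{-h}+|S|^{-2h}Y^{2+\eps}\ll Y^{-2+7\eps}\le q^{-5/2}.
$$
\end{proof}

\subsection{Ratios of linear forms}
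Recall that $L_i(x)=x_1+ix_2$. For $x\in\cC$ we have $L_i(x)=|g_ix|$, and
\begin{equation}\label{comparable}
L_k(x)\le L_i(x)<2L_k(x)\qquad(k\le i<2k).
\end{equation}

\begin{lem}\label{ratio}
Let $x=\gamma e_2$, where $\gamma$ is a word with letters at most $A$. If $k\le i<j<2k$, then $\mpq(L_i(x)/L_j(x))\le4k^2(A+2)$.
\end{lem}

\begin{proof}
We claim that every $u\in\Z^2$ with $u\cdot x\ne0$ satisfies
\begin{equation}\label{dioph}
|u\cdot x|\max(|u_1|,|u_2|)\ge x_2/(A+2).
\end{equation}
This is clear if $u_1=0$ or $|u_1|\ge x_2$. Otherwise $q_r\le|u_1|<q_{r+1}$ for two consecutive denominators of convergents of $x_1/x_2$. The law of best approximation then gives
$$
|u\cdot x|/x_2\ge1/(q_r+q_{r+1})\ge1/((A+2)|u_1|).
$$

Now let $P/Q$ be a convergent of $L_i/L_j$ which is followed by the partial quotient $c$. Then $0\le P\le Q$ and
$$
0<|QL_i-PL_j|\le L_j/(cQ)\le2kx_2/(cQ).
$$
Here $QL_i-PL_j=u\cdot x$ with $u=(Q-P,Qi-Pj)$, whose entries are at most $2kQ$ in size. So \eqref{dioph} gives $c\le4k^2(A+2)$.
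\end{proof}

\section{Size and reduction mod $q$}

\subsection{Twisted averages}

\begin{defn}
For an irreducible representation $\pi$ of level $q$ and $t\in\R$, put $K:=\max(q,|t|)$ and
$$
\beta_n(\pi,t):=\sup_{u,v\in\cC}\big\|\E\,(u^\top\gamma_nv)^{it}\,\pi(\gamma_n)\big\|,
$$
where the norm is the operator norm.
\end{defn}

Conditioning on $b_n$ shows that $\beta_n\le\beta_{n-1}$. We first obtain a saving for words of length about $\log K$, and then iterate it.

\begin{lem}\label{block}
If $R^j\ge K^{4/3}$, then $\beta_{2j}(\pi,t)\ll K^{-1/5}$.
\end{lem}

\begin{proof}
Suppose first that $K=q$. The operator is $\sum_{g\in G_q}f(g)\pi(g)$ with $|f(g)|\le\PP(\gamma_{2j}\equiv g)$. By Plancherel's formula, Lem.~\ref{flat}(b) and Lem.~\ref{dimension}, the square of its norm is at most
$$
\frac{|G_q|}{\dim\pi}\sum_g|f(g)|^2\ll\frac{q^3}{q^{9/10}}\,q^{-5/2}=q^{-2/5}.
$$

Suppose next that $K=|t|$. Write $\gamma_{2j}=\gamma'\gamma''$ with $\gamma',\gamma''\in S^j$, and let $y,z$ be the slopes of $\gamma'^\top u$ and $\gamma''v$. Then
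$$
u^\top\gamma_{2j}v=|\gamma'^\top u|\,|\gamma''v|\,(1+yz).
$$
So the operator sends a unit vector $\xi$ to a vector of norm at most $\E_{\gamma'}\|H(y)\|$, where
$$
H(y):=\E_{\gamma''}\,(1+yz)^{it}|\gamma''v|^{it}\pi(\gamma'')\xi .
$$
The function $\|H\|^2$ is $2K$-Lipschitz. Cutting $[0,1]$ into $\lfloor K^2\rfloor$ equal intervals and using Lem.~\ref{flat}(a), we get
$$
\E_{\gamma'}\|H(y)\|^2\ll K^{4\eps}\int_0^1\|H(y)\|^2dy+K^{-1}.
$$
Expand the square with an independent copy $z'$ of $z$. The phase $t\log\frac{1+yz}{1+yz'}$ has $y$-derivative $\frac{t(z-z')}{(1+yz)(1+yz')}$, which is monotonic and of size at least $K|z-z'|/4$. By the first derivative test and Lem.~\ref{flat}(a),
$$
\int_0^1\|H\|^2\ll\PP(|z-z'|\le K^{-1/2})+K^{-1/2}\ll K^{-1/2+\eps}.
$$
Thus the norm is $\ll K^{-1/4+5\eps/2}\le K^{-1/5}$.
\end{proof}

\begin{lem}\label{iterate}
For $h\ge1$ and $n\ge0$ we have
$$
\beta_n\le(1+|t|R^{-h})\big(\beta_h+(2+|t|)R^{-h}\big)^{\lfloor n/2h\rfloor}.
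$$
\end{lem}

\begin{proof}
Fix $u\in\cC$ and put $F_n(y)=\E\,(u^\top\gamma_nv_y)^{it}\pi(\gamma_n)$. Let $a_n$ and $d_n$ be the maxima of $\|F_n\|$ and $\|F_n'\|$ on $[0,1]$. Then $a_0=1$ and $d_0\le|t|$. With $\gamma$ uniform in $S^{2h}$,
$$
F_{n+2h}(y)=\E\,|\gamma v_y|^{it}F_n(\gamma(y))\pi(\gamma).
$$
Put $r=R^{-h}$. Differentiating and using \eqref{deriv}, we get $d_{n+2h}\le|t|a_n+r^4d_n$.

Next write $\gamma=\gamma'\gamma''$ with $\gamma',\gamma''\in S^h$, and let $y'$ be the slope of $\gamma'e_2$. Replacing $F_n(\gamma(y))$ by $F_n(y')$ costs at most $r^2d_n$. Since $|\gamma v_y|=(\gamma'^\top e_2)^\top\gamma''v_y$, the remaining average over $\gamma''$ has norm at most $\beta_h$. Hence $a_{n+2h}\le\beta_ha_n+r^2d_n$. Together,
$$
a_{n+2h}+rd_{n+2h}\le\big(\beta_h+(2+|t|)r\big)(a_n+rd_n).
$$
The lemma follows by induction and the monotonicity of $\beta_n$.
\end{proof}

\begin{prop}\label{decay}
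There are an integer $K_0$ and $\sigma_0>0$ such that the following hold, with $q_0:=K_0!$.
\begin{enumerate}
\item[(a)] If $K\ge K_0$, then $\beta_n(\pi,t)\le2K^{1/6}N^{-1/36}$.
\item[(b)] If $\pi$ is an irreducible representation of $G_{q_0}$ with $\dim\pi\ge2$, and $|t|\le K_0$, then $\beta_n(\pi,t)\ll N^{-\sigma_0}$.
\item[(c)] If $n^{-2/5}\le|t|\le K_0$, then $\beta_n(1,t)\ll n^{-2}$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $j$ be minimal with $R^j\ge K^{4/3}$ and put $h=2j$. If $K_0$ is large, then $K^{8/3}\le R^h\le K^3$, and Lem.~\ref{block} gives $\beta_h+(2+|t|)R^{-h}\le K^{-1/6}$. By Lem.~\ref{iterate},
$$
\beta_n\le2K^{1/6}K^{-n/(12h)}\le2K^{1/6}N^{-1/36}.
$$

(b) Suppose that $\|\E\,z_{b_1}\pi(b_1)\|=1$ for some complex numbers $z_b$ of modulus one. Then there is a unit vector $\xi$ for which all the vectors $z_b\pi(b)\xi$ coincide. By Lem.~\ref{alphabet}(3) the line through $\xi$ is invariant, which is impossible. By compactness, and since there are finitely many $\pi$, we have $\beta_1(\pi,t)\le1-c$ with $c>0$ independent of $\pi$ and $t$. Now apply Lem.~\ref{iterate} with a large fixed $h$.

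(c) By (a) there is $h_0$ such that $\beta_{h_0}(1,t')\le1/2$ for $K_0\le|t'|\le2K_0$. This applies to $t'=\ell t$ with $\ell=\lceil K_0/|t|\rceil$. For any real random variable $Z$, the inequality $1-\cos\ell z\le\ell^2(1-\cos z)$ gives
$$
1-|\E e^{i\ell Z}|\le\ell^2(1-|\E e^{iZ}|).
$$
Hence $\beta_{h_0}(1,t)\le1-t^2/(8K_0^2)$. Lem.~\ref{iterate} with $h=\lceil\log n\rceil$ now gives $\beta_n\ll\exp(-cn^{1/5}/\log n)$ for some $c>0$.
\end{proof}

\subsection{Densities}\label{densities}
From now on we fix an integer $k\ge2$ and a word $\gamma_*$ of even length, possibly empty. Our random point is
$$
\bx:=\gamma_*\gamma_ne_2 .
$$
Let $k\le i<2k$. We write $L$ for the form $L_i$, and also for the random integer $L_i(\bx)$. Note that $L=u^\top\gamma_ne_2$ with $u=(g_i\gamma_*)^\top e_2\in\cC$. For $y\in\R$ and $x\in\cV_{q_0}$ define
\begin{align*}
\rho(y)=\rho_i(y)&:=\frac1{2\pi}\int_{-K_0}^{K_0}\E\big[L^{it}\big]e^{-ity}dt,\\
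D(y,x)&:=\frac{|\cV_{q_0}|}{2\pi}\int_{-K_0}^{K_0}\E\big[L^{it}\one_{\bx\equiv x\ (q_0)}\big]e^{-ity}dt .
\end{align*}
These functions are real. They and each of their $y$-derivatives are $O(1)$.

\begin{prop}\label{smooth}
We have $D(y,x)=\rho(y)+O(N^{-\sigma_0})$. Moreover, let $X>0$, let $\psi$ be smooth and supported in $[1/4,4]$, and let $\Psi$ be a function on $\cV_r$ with $|\Psi|\le1$. Then
$$
\E\big[\psi(L/X)\Psi(\bx)\big]=\int_0^\infty\psi(s/X)\,\E^*\big[D(\log s,x)\Psi(x)\big]\frac{ds}s+O\big(r^2\|\psi\|_{C^2}N^{-1/36}\big).
$$
\end{prop}

\begin{proof}
Consider the permutation representation on $\ell^2(\cV_{q})$, for any $q$. Let $\mathcal H$ be an invariant subspace closed under complex conjugation, and let $f\in\mathcal H$. Since $f(\bx)=\langle\gamma_*\gamma_n\delta_{e_2},\bar f\rangle$, we have
\begin{equation}\label{coefficient}
\big|\E[L^{it}f(\bx)]\big|\le\|f\|_2\max_\pi\beta_n(\pi,t),
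\end{equation}
where $\pi$ runs over the irreducible constituents of $\mathcal H$.

A one-dimensional constituent of $\ell^2(\cV_{q_0})$ is trivial on the stabilizer of every point. It is therefore trivial on $T$ and $T^\top$, and consists of the constants. So Prop.~\ref{decay}(b) applies to the functions of mean zero. Taking $f=|\cV_{q_0}|\delta_x-1$ proves the first assertion.

For the second, regard $\Psi$ as a function on $\cV_{rq_0}$. Let $\Psi_0$ be its average over the fibres of $\cV_{rq_0}\to\cV_{q_0}$. These fibres are the orbits of the kernel of $G_{rq_0}\to G_{q_0}$. Hence $\Psi-\Psi_0$ lies in a subspace whose constituents have levels not dividing $q_0$, and such levels exceed $K_0$. By Fourier inversion,
$$
\psi(L/X)=\frac1{2\pi}\int\hat\psi(t)X^{-it}L^{it}dt,\qquad\hat\psi(t):=\int_0^\infty\psi(s)s^{-it}\frac{ds}s\ll\frac{\|\psi\|_{C^2}}{(1+|t|)^2}.
$$
The contribution of $\Psi_0$ and $|t|\le K_0$ is exactly the main term. For $\Psi-\Psi_0$ and all $t$, and for $\Psi_0$ and $|t|>K_0$, Prop.~\ref{decay}(a) bounds \eqref{coefficient} by $O(r(r+|t|)^{1/6}N^{-1/36})$. Integration over $t$ gives the error term.
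\end{proof}

The next lemma will supply lower bounds for $\rho$.

\begin{lem}\label{harnack}
For fixed $H\ge0$ and all $y\in\R$,
$$
\PP(|\log L-y|\le H)\le4(H+1)\rho(y)+O_H(n^{-6/5}).
$$
\end{lem}

\begin{proof}
Let $\kappa\ge0$ be smooth and even, supported in $[-1,1]$ and of integral one. Put
$$
G(y):=\E\,\kappa(\log L-y)=\frac1{2\pi}\int\hat\kappa(t)\,\E[L^{it}]e^{-ity}dt .
$$
Here $\hat\kappa(t)=1+O(t^2)$, and $\hat\kappa$ decays rapidly. By Prop.~\ref{decay}(a) and (c), both $G-\rho$ and $G''$ are $O(n^{-6/5})$. Since $G\ge0$,
$$
G(y+s)\le G(y+s)+G(y-s)\le2\rho(y)+O\big((1+s^2)n^{-6/5}\big).
$$
The probability is at most the integral of the left side over $|s|\le H+1$.
\end{proof}

\section{Exponential sums and the level of distribution}

In this section $X$ is large, $n$ is such that
\begin{equation}\label{NX}
X^{1-\eps}\ll N\ll X,
\end{equation}
and $Q:=X^{1/400}$. Put $\sigma:=\min(\sigma_0/2,1/2000)$. Our goal is the following.

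\begin{thm}\label{level}
Let $d\le Q$ and let $\Phi$ be a function on $\cV_d$ with $|\Phi|\le1$. Then
\begin{equation}\label{levelI}
\E\big[\psi_0(L/X)\Phi(\bx)\big]=\E^*[\Phi]\int_0^\infty\psi_0(s/X)\rho(\log s)\frac{ds}s+O(d^2X^{-\sigma})
\end{equation}
and
\begin{equation}\label{levelII}
\sum_{\substack{X<l\le2X\\ l\ \mathrm{prime}}}\Big|\E\big[\one_{L=l}\Phi(\bx)\big]-\zeta(2)\frac{\rho(\log l)}l\cdot\frac1d\sum_{z\bmod d}\Phi(l-iz,z)\Big|\ll d^2X^{-\sigma}.
\end{equation}
\end{thm}

Formula \eqref{levelI} follows at once from Prop.~\ref{smooth}. For \eqref{levelII} we study the exponential sum
$$
F(\alpha):=\E\big[\Phi(\bx)e(\alpha L)\big].
$$
Let $\fM(Q)\subset\R/\Z$ be the union of the arcs $|\alpha-a/r|\le Q/X$ with $r\le Q$ and $(a,r)=1$. These arcs are disjoint.

\subsection{Minor arcs}
Given $n=n_1+n_2$, write $\gamma_n=\gamma'\gamma''$ with $\gamma'\in S^{n_1}$ and $\gamma''\in S^{n_2}$. Then
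$$
L=u\cdot v,\qquad u:=(g_i\gamma_*\gamma')^\top e_2,\quad v:=\gamma''e_2 .
$$
The vectors $u$ and $v$ are independent, primitive and in $\cC$, and they determine $\gamma'$ and $\gamma''$. Once the class of $v$ modulo $d$ is fixed, $\Phi(\bx)$ depends on $u$ only. Thus $F$ is a sum of at most $d^2$ bilinear forms
\begin{equation}\label{bilinear}
F_0(\alpha)=\E\big[f(u)f'(v)e(\alpha\,u\cdot v)\big],\qquad|f|,|f'|\le1 .
\end{equation}

\begin{lem}\label{sup}
If $\alpha\notin\fM(Q/2)$, then $F(\alpha)\ll d^2X^{3\eps}Q^{-1}$.
\end{lem}

\begin{proof}
By Dirichlet's theorem there is a reduced fraction $a/r$ with $r\le2X/Q$ and $|\alpha-a/r|\le Q/(2rX)\le r^{-2}$. By hypothesis $r>Q/2$. Take $n_1=\lfloor n/2\rfloor$. Then $u,v\in[0,Y]^2$ for some $Y\asymp X^{(1+\eps)/2}$.

Let $\mathcal A$ be the matrix $(e(\alpha hh'))_{0\le h,h'\le Y}$. As $h$ runs over at most $r/2$ consecutive integers, the points $h\alpha$ are $1/(2r)$-separated modulo $1$. Bounding the row sums of $\mathcal A\mathcal A^*$, we get
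$$
\|\mathcal A\|^2\ll\sum_{|h|\le Y}\min(Y,\|h\alpha\|^{-1})\ll(Y^2/r+Y+r)\log X\ll X^{1+\eps}Q^{-1}\log X .
$$
The form \eqref{bilinear} has matrix $\mathcal A\otimes\mathcal A$, whose norm is $\|\mathcal A\|^2$. The product of the $\ell^2$-norms of its two coefficient sequences is at most $|S|^{-n/2}\ll X^{-1+3\eps/2}$.
\end{proof}

\begin{lem}\label{large}
For $\lambda>0$ we have
$$
\meas\{\alpha\in\R/\Z: |F(\alpha)|>\lambda\}\ll d^{8/3}X^{-1+4\eps}\lambda^{-4/3}.
$$
\end{lem}

\begin{proof}
Let $E\subset\R/\Z$ have measure $Z/X$. We will show that
\begin{equation}\label{L1}
\int_E|F|\ll d^2X^{-1+3\eps}Z^{1/4}.
\end{equation}
Applying this to the set in the lemma gives the result. For $Z\le1$, \eqref{L1} is trivial.

For $1<Z\le X$, choose $n_1$ so that $U:=R^{n_1}$ satisfies $U\le Z^{1/4}<RU$. Put $Y=R^{(1+\eps)n_2}$. Then
$$
U\le|u|\ll U^{1+\eps},\qquad v\in[0,Y]^2,\qquad Y\gg X^{1-\eps}/U,
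$$
and $v$ takes each value with probability $\ll X^{3\eps}Y^{-2}$. In particular $Y>2|u|$. For a suitable function $c(\alpha)$ of modulus one, Cauchy's inequality gives
$$
\Big(\int_E|F_0|\Big)^2\ll\frac{X^{3\eps}}{Y^2}\sum_{v\in\Z^2}\varpi(v/Y)\Big|\E_u\,f(u)\int_Ec(\alpha)e(\alpha\,u\cdot v)\,d\alpha\Big|^2.
$$
Here $\varpi\ge0$ is a Schwartz function which is at least $1$ on $[0,1]^2$ and whose Fourier transform is supported in $[-1,1]^2$. By Poisson summation the right side is
$$
\ll X^{3\eps}\,\E_{u,u'}\meas\{(\alpha,\alpha')\in E^2:\|\alpha u-\alpha'u'\|\le1/Y\},
$$
where $u'$ is an independent copy of $u$.

If $u\ne u'$, these vectors are linearly independent. Then $(\alpha,\alpha')\mapsto\alpha u-\alpha'u'$ preserves Haar measure on $(\R/\Z)^2$, so the measure is at most $4Y^{-2}$.

The case $u=u'$ has probability at most $U^{-2+\eps}$. In this case the condition on the second coordinate gives $\alpha-\alpha'=(a+\vartheta)/u_2$ with $a\in\Z$ and $|\vartheta|\le1/Y$. The condition on the first gives $\|au_1/u_2\|\le2/Y<1/u_2$, so $u_2\mid a$. Hence the measure is at most $2Z/(XUY)$.

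Altogether,
$$
\Big(\int_E|F_0|\Big)^2\ll X^{-2+5\eps}(U^2+ZU^{-2})\ll X^{-2+5\eps}Z^{1/2},
$$
and \eqref{L1} follows.
\end{proof}

Now put $F_1(\alpha):=\E[\psi_0(L/X)\Phi(\bx)e(\alpha L)]$.

\begin{prop}\label{minor}
We have $\int_{\alpha\notin\fM(Q)}|F_1|^2\ll d^4X^{-1-1/1000}$.
\end{prop}

\begin{proof}
Integrate the bound of Lem.~\ref{large} against $2\lambda\,d\lambda$, up to the bound of Lem.~\ref{sup}. This gives
$$
\int_{\alpha\notin\fM(Q/2)}|F|^2\ll d^4X^{-1+6\eps}Q^{-2/3}\le d^4X^{-1-1/1000}.
$$
Write $\psi_0(s)=\int\phi(\xi)e(\xi s)d\xi$ with $\phi$ a Schwartz function. Then $F_1(\alpha)=\int\phi(\xi)F(\alpha+\xi/X)d\xi$. The range $|\xi|>Q/2$ contributes $O(1/X)$. If $|\xi|\le Q/2$ and $\alpha\notin\fM(Q)$, then $\alpha+\xi/X\notin\fM(Q/2)$. Minkowski's inequality completes the proof.
\end{proof}

\subsection{Major arcs}

\begin{lem}\label{singular}
Let $\Psi$ be a function on $\cV_{d'}$ with $\Psi\ll1$, and let $l>\max(d',Q)$ be prime. Then
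$$
\sum_{r\le Q}\E^*\big[\Psi(x)c_r(L(x)-l)\big]=\frac{\zeta(2)}{d'}\sum_{z\bmod d'}\Psi(l-iz,z)+O(d'^2/Q).
$$
\end{lem}

\begin{proof}
Denote the $r$-th term by $A_r$. Let $p$ be prime and $h\ge2$. Given $x$ modulo $p^{h-1}$, the value $L(x)$ modulo $p^h$ is uniform in its class modulo $p^{h-1}$, and $c_{p^h}$ has mean zero on such a class. Hence $A_r=0$ unless $r=r_1r_2$, where $r_1\mid d'$ and $r_2$ is squarefree and prime to $d'$. For $p\ne l$,
$$
\E^*c_p(L(x)-l)=p\cdot\frac p{p^2-1}-1=\frac1{p^2-1}.
$$
So $A_r=A_{r_1}\prod_{p\mid r_2}(p^2-1)^{-1}$ for $r\le Q$. Since $A_{r_1}\ll r_1$, summing the right side without the restriction $r_1r_2\le Q$ introduces an error $\ll\sum_{r_1\mid d'}r_1^2/Q\ll d'^2/Q$. The unrestricted sum is
$$
d'\,\E^*\big[\Psi\,\one_{L\equiv l\ (d')}\big]\prod_{p\nmid d'}(1-p^{-2})^{-1}.
$$
The points of $\cV_{d'}$ with $L\equiv l$ are the $(l-iz,z)$ with $z$ arbitrary. The formula for $|\cV_{d'}|$ gives the result.
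\end{proof}

\begin{proof}[Proof of \eqref{levelII}]
For $X<l\le2X$ we have
$$
\E[\one_{L=l}\Phi(\bx)]=\int_0^1F_1(\alpha)e(-\alpha l)\,d\alpha .
$$
By Cauchy's inequality, Parseval's identity and Prop.~\ref{minor}, the integrals over the complement of $\fM(Q)$ contribute $O(d^2X^{-1/2000})$ to \eqref{levelII}.

For $\alpha=a/r+\vartheta\in\fM(Q)$, apply Prop.~\ref{smooth} with $\psi(s)=\psi_0(s)e(\vartheta Xs)$ and $\Psi=\Phi\,e(aL/r)$, whose period is at most $Q^2$. Writing $h_x(s):=\psi_0(s/X)D(\log s,x)/s$, we get
$$
F_1(\alpha)=\E^*\Big[\Phi(x)e(aL(x)/r)\int h_x(s)e(\vartheta s)ds\Big]+O(Q^6N^{-1/36}).
$$
Since $\fM(Q)$ has measure $O(Q^3/X)$, the error integrates to $O(1/(QX))$. We have $h_x^{(4)}\ll X^{-5}$, so Fourier inversion gives
$$
\int_{|\vartheta|\le Q/X}\int h_x(s)e(\vartheta(s-l))\,ds\,d\vartheta=h_x(l)+O\big(1/(Q^3X)\big).
$$
Summing over $a$ and $r$, we find that the integral over $\fM(Q)$ equals
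$$
\frac1l\sum_{r\le Q}\E^*\big[\Phi(x)D(\log l,x)c_r(L(x)-l)\big]+O\big(1/(QX)\big).
$$
Apply Lem.~\ref{singular} with $d'=dq_0$, and then replace $D$ by $\rho+O(N^{-\sigma_0})$. This gives the main term of \eqref{levelII}, with an error $O((d^2/Q+N^{-\sigma_0})/X)$ for each prime $l$.
\end{proof}

\section{Primes among the linear forms}

\subsection{Sieve weights}\label{weights}
Put
$$
w=\log\log\log X,\qquad W=\prod_{p\le w}p,\qquad B=\frac{\varphi(W)}W\log X .
$$
Let $\mathbf d=(d_j)$ and $\mathbf d'=(d_j')$ be $k$-tuples of positive integers. A dash on a sum over $\mathbf d,\mathbf d'$ means that $W$ and the least common multiples $[d_j,d_j']$ are pairwise coprime. We quote two results.

First, let $F_j,G_j$ be fixed smooth compactly supported real functions on $[0,\infty)$. By \cite[Lemma 4.1 of the arXiv version]{Pol}, as $X\to\infty$,
\begin{multline}\label{polymath}
\sideset{}{'}\sum_{\mathbf d,\mathbf d'}\prod_j\frac{\mu(d_j)\mu(d_j')}{[d_j,d_j']}F_j\Big(\frac{\log d_j}{\log X}\Big)G_j\Big(\frac{\log d_j'}{\log X}\Big)\\
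=\Big(\prod_j\int_0^\infty F_j'G_j'+o(1)\Big)B^{-k}.
\end{multline}

Second, for a square-integrable real function $f$ of compact support on $[0,\infty)^k$, put $I(f)=\int f^2$ and $J_i(f)=\int(\int f\,dt_i)^2$, the outer integral being over the other variables. By \cite[Proposition 4.3]{May}, for all large $k$ there is a nonzero $f$ supported on $\sum t_j\le1$ with
$$
\sum_iJ_i(f)>(\log k-2\log\log k-2)I(f).
$$

We use these in the following form. Put $\theta:=\sigma/10$, and let the indices run over $k\le j<2k$.

\begin{lem}\label{lambda}
Let $k$ be large. There are constants $I>0$ and $J_i\ge0$ with $\sum_iJ_i\ge\frac12\theta I\log k$, and real numbers $\lambda_{\mathbf d}\ll1$ supported on $\prod d_j\le X^\theta$, such that
\begin{align*}
\Sigma&:=\sideset{}{'}\sum_{\mathbf d,\mathbf d'}\frac{\lambda_{\mathbf d}\lambda_{\mathbf d'}}{\prod_j[d_j,d_j']}=(I+o(1))B^{-k},\\
\Sigma_i&:=\sideset{}{'}\sum_{d_i=d_i'=1}\frac{\lambda_{\mathbf d}\lambda_{\mathbf d'}}{\prod_j[d_j,d_j']}=(J_i+o(1))B^{1-k}.
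\end{align*}
\end{lem}

\begin{proof}
After rescaling, we have a function $f$ supported on the simplex $\sum t_j\le\theta$ with $\sum J_i(f)>\frac12\theta I(f)\log k$. The functionals are continuous on $L^2$ of this simplex. So we may assume that $f$ is a finite sum of products $\prod f_j(t_j)$ of smooth functions, each product being supported inside the simplex. Put
$$
\lambda_{\mathbf d}=\prod_j\mu(d_j)\int_{\{t:\ t_j\ge\log d_j/\log X\text{ for all }j\}}f(t)\,dt .
$$
Now apply \eqref{polymath} term by term, in $k$ and in $k-1$ variables.
\end{proof}

\subsection{The weighted sums}\label{sums}

\begin{thm}\label{forms}
There is a constant $C_1$, depending only on $\eps$ and $S$, with the following property. Let $m\ge2$, $0<\eta\le1$ and $k\ge\exp(C_1m/\eta)$, and let $\gamma_*$ be a word of even length. Let $X$ be sufficiently large in terms of these data, and let $\cP$ be a set of at least $\eta X/\log X$ primes in $(X,2X]$. Then for some $n$ there are $\gg X^{2-5\eps}$ words $\gamma\in S^n$ such that at least $m$ of the numbers $L_i(\gamma_*\gamma e_2)$, $k\le i<2k$, belong to $\cP$.
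\end{thm}

\begin{proof}
The proof has four steps.

\emph{Step 1: the choice of $n$.}
When $n$ increases by one, $L_k(\bx)=|g_k\gamma_*\gamma_n|$ is multiplied by a factor between $R$ and $R^2$. So every sequence $b_1,b_2,\ldots$ has some $1\le n\le\log X$ with $X<L_k\le R^2X$. Hence we can fix $n$ such that
$$
\PP(X<L_k\le R^2X)\ge1/\log X .
$$
By Lem.~\ref{alphabet}(1), this $n$ satisfies \eqref{NX}. In particular $n\asymp\log X$. Lem.~\ref{harnack} with $H=\log(4R^2)$ gives $\rho_k(\log s)\gg1/\log X$ for $X/4\le s\le4X$. Therefore
$$
\varrho:=\int_0^\infty\psi_0(s/X)\rho_k(\log s)\frac{ds}s\gg\frac1{\log X}.
$$
By \eqref{levelI} with $\Phi=1$, we have $\varrho\le\PP(X/4\le L_k\le4X)+O(X^{-\sigma})$. On this event, \eqref{comparable} gives $|\log L_i-\log l|\le\log8$ for all $i$ and all $l\in(X,2X]$. Since $4(1+\log8)<13$, Lem.~\ref{harnack} yields $\rho_i(\log l)\ge\varrho/14$ for large $X$. Consequently
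\begin{equation}\label{mass}
\sum_{l\in\cP}\frac{\rho_i(\log l)}l\ge\frac{\eta\varrho}{28\log X}.
\end{equation}

\emph{Step 2: the weight.}
For a primitive vector $x$ put
$$
\nu(x):=\one_{W\mid x_2}\Big(\sum_{d_j\mid L_j(x)\text{ for all }j}\lambda_{\mathbf d}\Big)^2 .
$$
We may assume $w\ge2k$. If $W\mid x_2$, then $W$ and the numbers $L_j(x)$ are pairwise coprime. Thus
$$
\nu=\sideset{}{'}\sum_{\mathbf d,\mathbf d'}\lambda_{\mathbf d}\lambda_{\mathbf d'}\Phi_{\mathbf d,\mathbf d'},\qquad\Phi_{\mathbf d,\mathbf d'}(x):=\one_{W\mid x_2}\prod_j\one_{[d_j,d_j']\mid L_j(x)} .
$$
There are at most $X^{2\theta+o(1)}$ terms, and each has period $d=W\prod[d_j,d_j']\le X^{2\theta+o(1)}$. When we apply Thm.~\ref{level} term by term, the total error is therefore $\ll X^{6\theta-\sigma+o(1)}\ll X^{-\sigma/3}$. This is negligible compared with
$$
\Delta:=\zeta(2)\varrho\,\frac{\varphi(W)}{W^2}B^{-k}\gg(\log X)^{-k-2}.
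$$

\emph{Step 3: evaluation of the sums.}
Under $\E^*$, the condition $W\mid x_2$ has probability
$$
\prod_{p\le w}\frac1{p+1}\le\zeta(2)\frac{\varphi(W)}{W^2}.
$$
For each prime $w<p\le X^\theta$, the $k$ events $p\mid L_j(x)$ are mutually exclusive and have probability $1/(p+1)$ each. Different primes are independent. If these probabilities were $1/p$, the mean of the square in $\nu$, given $W\mid x_2$, would be exactly $\Sigma$. The true probability of any configuration of these events is at most its modified probability times
$$
\prod_{p>w}\frac{1-k/(p+1)}{1-k/p}=1+o(1).
$$
As the square is non-negative, \eqref{levelI} gives
\begin{equation}\label{S0}
\E\big[\psi_0(L_k/X)\nu(\bx)\big]\le(I+o(1))\Delta .
\end{equation}

Next let $l\in\cP$. At $x=(l-iz,z)$ we have $L_j(x)=l+(j-i)z$. So the mean of $\Phi_{\mathbf d,\mathbf d'}(l-iz,z)$ over $z$ is zero unless $d_i=d_i'=1$, and in that case it is $1/(W\prod[d_j,d_j'])$. By \eqref{levelII} and \eqref{mass},
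\begin{equation}\label{Si}
\begin{split}
\E\big[\one_{\cP}(L_i)\nu(\bx)\big]&=\frac{\zeta(2)\Sigma_i}W\sum_{l\in\cP}\frac{\rho_i(\log l)}l+O(X^{-\sigma/3})\\
&\ge\Big(\frac{\eta J_i}{28}+o(1)\Big)\Delta .
\end{split}
\end{equation}
The errors are uniform in $\cP$, because the absolute value in \eqref{levelII} is inside the sum.

\emph{Step 4: conclusion.}
Choose $C_1\ge112/\theta$, and so large that Lem.~\ref{lambda} applies. Then $\eta\sum_iJ_i/28\ge2mI$. By \eqref{S0} and \eqref{Si},
$$
\E\Big[\Big(\sum_i\one_{\cP}(L_i)-m\,\psi_0(L_k/X)\Big)\nu(\bx)\Big]\gg\Delta .
$$
If some $L_i$ lies in $\cP$, then $\psi_0(L_k/X)=1$ by \eqref{comparable}. So the integrand is positive only when more than $m$ of the $L_i$ lie in $\cP$. By the divisor bound it is then $O(X^\eps)$. Hence this event has probability $\gg X^{-2\eps}$. Finally $|S|^n\ge N^{2-\eps}\gg X^{2-3\eps}$.
\end{proof}

\subsection{Proof of the main theorem}

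\begin{proof}[Proof of Thm.~\ref{main}]
Apply Thm.~\ref{forms} with $\min(\eps/6,10^{-4})$ in place of $\eps$, with $\gamma_*$ empty and with $k=\lceil\exp(C_1m/\eta)\rceil$. Each word obtained gives a subset of $\cP$ with $m$ elements. Let $A$ be the largest letter occurring in $S$. By Lem.~\ref{ratio}, all ratios in the subset have
$$
\mpq\le4k^2(A+2)\le\exp(Cm/\eta)
$$
for a suitable $C=C(\eps)$. Two of the values $L_i(x)$, together with their indices, determine $x$. So each subset arises from at most $k^2$ words, and there are at least $X^{2-\eps}$ subsets for large $X$.

For the last assertion, take $\eps=1$, $m=2$, $\eta=1/2$, and let $\cP$ consist of all primes in $(X,2X]$.
\end{proof}

\section{Applications and examples}

\subsection{Prime numerators for most primes}

\begin{proof}[Proof of Cor.~\ref{most}]
Let $C=C(1)$ and $\eta=2C/\log M$. If $\eta>1$, the claim is trivial. Otherwise let $\cP$ be the set of exceptional primes in $(Y,2Y]$, where $Y$ is large. This set contains no pair $p<q$ with $\mpq(p/q)\le M=\exp(2C/\eta)$. Hence $|\cP|<\eta Y/\log Y$ by Thm.~\ref{main}. Sum over $Y=X/2,X/4,\ldots$ down to $\sqrt X$.
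\end{proof}

In particular, if $M(q)\to\infty$ however slowly, then almost every prime $q$ has a prime numerator $p$ with $\mpq(p/q)\le M(q)$.

\subsection{A badly approximable number}

\begin{proof}[Proof of Thm.~\ref{bad}]
Fix $k$ as in Thm.~\ref{forms} for $m=2$ and $\eta=1/2$. This $k$ does not depend on $\gamma_*$. Start with $\gamma_*$ empty. Given $\gamma_*$, the theorem provides $\gamma\in S^n$ such that two of the numbers $L_i(x)$ are prime at $x=\gamma_*\gamma e_2$. Replace $\gamma_*$ by $\gamma_*\gamma g_{4k}g_{4k}$ and repeat.

In the limit we get the continued fraction of a badly approximable number $y\in(0,1)$. Each vector $x$ of the construction gives a convergent $y_0=x_1/x_2$ with $|y-y_0|\le1/(4kx_2^2)$. Some pair $i<j$ has $L_i(x)$ and $L_j(x)$ prime for infinitely many of these $x$. Put $\alpha=(y+i)/(y+j)$. This is badly approximable, being the image of $y$ under a rational M\"obius transformation. For those $x$,
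$$
L_j(x)^2\Big|\alpha-\frac{L_i(x)}{L_j(x)}\Big|=(j-i)\,\frac{y_0+j}{y+j}\,x_2^2|y-y_0|<\frac12 .
$$
By Legendre's criterion, $L_i(x)/L_j(x)$ is a convergent of $\alpha$.
\end{proof}

\subsection{Sharpness}
By Hensley's count, $X^{2-\eps}$ in Thm.~\ref{main} cannot be replaced by $X^{2-o(1)}$ while the partial quotients stay bounded.

The bound must also depend on $m$ and $\eta$. Indeed, let $\eta\le1/2$ and let $\cP$ be the set of primes in $(X,(1+2\eta)X]$. Among any $m$ of them there are two with $0<q-p\le2\eta X/(m-1)$. The second partial quotient of $p/q$ is then at least $\lfloor(m-1)/(2\eta)\rfloor$. So the best bound lies between a multiple of $m/\eta$ and $\exp(Cm/\eta)$.

Our constants are effective but very large. The method does not show that a single $M$ serves for every prime denominator $q$, and we leave this open.

\appendix
\section{Congruent matrices and representations of $\SL_2(\Z/q\Z)$}

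\begin{lem}\label{pairs}
Let $1\le q\le Y$. The number of pairs $\gamma\ne\gamma'$ in $\SL_2(\Z)$ with entries in $[0,Y]$ and $\gamma\equiv\gamma'\pmod q$ is $\ll_\eps(Y/q)^4Y^{1+\eps}$.
\end{lem}

\begin{proof}
Write $\gamma'=\gamma+qZ$. There are $O((Y/q)^4)$ choices for $Z\ne0$. For fixed $Z$, the condition $\det\gamma'=\det\gamma$ is a nontrivial linear equation
$$
z_1a+z_2b+z_3c+z_4d=z_0
$$
in the entries of $\gamma$, with integer coefficients $O(Y^2)$. After permuting rows and columns we may assume that $z_4\ne0$ and $ad-bc=\pm1$. Eliminating $d$ gives
$$
(z_4b+z_3a)(z_4c+z_2a)=z_2z_3a^2+z_4a(z_0-z_1a)\mp z_4^2 .
$$
The right side is a nonzero polynomial in $a$ of degree at most two. Each of its zeros contributes $O(Y)$ pairs $(b,c)$. Every other $a$ contributes $O(Y^\eps)$ pairs by the divisor bound. Finally $a,b,c$ determine $d$.
\end{proof}

The next lemma is classical, and goes back to Frobenius for prime $q$. We include a proof that covers the prime $2$.

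\begin{lem}\label{dimension}
An irreducible representation $\pi$ of level $q$ has $\dim\pi\ge q\prod_{p\mid q}\frac18\gg q^{9/10}$.
\end{lem}

\begin{proof}
Since $\pi$ is a tensor product over the prime powers exactly dividing $q$, we may assume that $q=p^h$. The kernel of $G_{p^h}\to G_{p^{h-1}}$ is generated by the conjugates of $T^{p^{h-1}}$. For $h=1$ this is clear. For $h\ge2$ the kernel is the additive group of matrices of trace zero modulo $p$, and this is spanned by the conjugate matrices
$$
\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad\begin{pmatrix}0&0\\-1&0\end{pmatrix},\quad\begin{pmatrix}-1&1\\-1&1\end{pmatrix}.
$$
Hence $\pi(T)$ has an eigenvalue $\xi$ which is a primitive $p^h$-th root of unity. For every unit $c$, the matrix $T^{c^2}$ is conjugate to $T$, so $\xi^{c^2}$ is also an eigenvalue. There are at least $p^h/8$ squares of units modulo $p^h$.
\end{proof}

\end{document}
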